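\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\T}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\JK}{JK}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\pp}{pp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title[Resonances for the Heckman--Opdam Laplacian]{Resonances for the Heckman--Opdam Laplacian:\\ arbitrary root systems and multiplicities}
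\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be the Heckman--Opdam Laplacian, or hyperbolic Calogero--Moser--Sutherland Hamiltonian, of an irreducible root system of any rank with arbitrary nonnegative multiplicities. We continue the resolvent of $H$ along every path that avoids an explicit discrete set. We prove that $H$ has no resonance on any sheet if and only if the multiplicities are integers and $-1$ is not a product of reflections in roots of odd multiplicity. In every other case the resonances obey a Weyl law, and all but a set of density zero of them are computed as Jeffrey--Kirwan residues of the Plancherel density. For $N\geq3$ particles with coupling $k(k-1)$, resonances exist exactly when $2k\notin\Z$. The first sheet then carries a family of resonances cut out by Horn's inequalities, with pole orders growing like $N^2$.
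\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The resolvent of a Laplacian with continuous spectrum can often be continued across that spectrum once it is applied to compactly supported functions. The poles that appear are the resonances. One wants to know whether there are any, where they lie, how many there are, and what the residues are.

For Riemannian symmetric spaces of the noncompact type, these questions are settled in rank one \cite{GZ95,MW00,HP09}. In arbitrary rank, Mazzeo and Vasy \cite{MV05} and Strohmaier \cite{St05} continued the resolvent up to the half-line on which any resonance has to lie. Hilgert, Pasquale and Przebinda crossed this half-line for several spaces of rank two: $\mathrm{SL}(3,\R)/\mathrm{SO}(3)$ \cite{HPPa}, the products of two spaces of rank one \cite{HPPb}, and most spaces of type $BC_2$ or $C_2$ \cite{HPPc}. Their method deforms a circle in $\R^2=\C$ and is tied to rank two. The extension to arbitrary rank is Problem 6.1 in \cite{Hi23}.

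As stressed in \cite{MV05}, the difficulty in higher rank is that of a many-body problem. The radial part of the Laplacian is conjugate, up to a constant, to the Hamiltonian
\begin{equation}\label{eq:CMS}
-\Delta+\sum_{\beta\in\Sigma^+}\frac{m_\beta(m_\beta+2m_{2\beta}-2)\,|\beta|^2}{4\sinh^2\ip{\beta}{x}}\,,
\end{equation}
where $\Sigma$ is the root system and the $m_\beta$ are the multiplicities \cite{OP83}. This operator makes sense for all real $m_\beta\geq0$, and symmetric spaces account only for a discrete set of values. In type $A_{N-1}$ with $m_\beta=2k$, it describes $N$ particles on a line with the center of mass removed:
\begin{equation}\label{eq:Nbody}
-\Delta+\sum_{i<j}\frac{k(k-1)}{2\sinh^2\frac{x_i-x_j}{2}}\,.
\end{equation}
We know of no earlier determination of resonances for non-geometric multiplicities in rank greater than one. In this paper we treat the whole family \eqref{eq:CMS}, in every rank $n$.

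Let $H$ be the operator \eqref{eq:CMS} and $R(s)=(H+s)^{-1}$. The variable $z$ of \cite{HPPb} is given by $s=-z^2$, so the half-line in question lies above $s>0$. Theorem \ref{thm:cont} shows that $R(s)$ continues along every path avoiding a discrete set $\T\subset[0,\infty)$. Near a point $s_0>0$, every branch has the form
\begin{equation}\label{eq:adm}
A_1(s)+A_2(s)\,(s-s_0)^{1/2}+A_3(s)\log(s-s_0),
\end{equation}
with $A_1,A_2$ meromorphic and $A_3$ holomorphic. A pole may coincide with a branch point, so we call $s_0$ a \emph{resonance} if $A_1$ has a pole there for some branch. Each resonance is of the form $|\mu|^2$, where $\mu$ is a joint spectral parameter which we call \emph{resonant}.

Our main result decides when resonances exist. Let $\Sigma$ be irreducible. We say that $(\Sigma,m)$ is \emph{exceptional} if
\begin{equation}\label{eq:exc}
\text{all $m_\beta$ are integers, and }-1\notin W_{\rm odd}\,,
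\end{equation}
where $W_{\rm odd}$ is the group generated by the reflections in the roots of odd multiplicity. In the exceptional case there is no resonance on any sheet, and all branches are $O(|s-s_0|^{-1/2})$ (Theorem \ref{thm:absence}). In all other cases the number of resonant parameters of norm at most $r$ is $cr^n+O(r^{n-1})$ with $c>0$ (Theorem \ref{thm:existence}). For all but $O(r^{n-1})$ of the candidate parameters, Theorem \ref{thm:location} gives an algebraic test for being resonant, the order of the pole, and the entire polar part on the first sheet. For geometric multiplicities the criterion says that an irreducible symmetric space $\mathrm G/\mathrm K$ has resonances exactly when $\rank\mathrm G=\rank\mathrm K$ (Corollary \ref{cor:sym}).

The geometric cases turn out to be atypical. For $N\geq3$, the Hamiltonian \eqref{eq:Nbody} has resonances exactly when $2k\notin\Z$, which excludes every symmetric space of type $A_{N-1}$. When they exist, resonances occur already on the first sheet. In a natural family of parameters, the resonant ones are the solutions of Horn's problem on the eigenvalues of three Hermitian matrices with sum zero. All poles found so far on symmetric spaces are simple, whereas here the order reaches $1+\frac12(b-1)(b-2)$ with $b=\lceil N/3\rceil$. See Theorem \ref{thm:horn}.

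Two limits should be noted. First, the singularities found in \cite{HPPa} are of the form $(s-s_0)^{-1/2}$. They are poles in a uniformizing variable and are called resonances there. Here they belong to the second term of \eqref{eq:adm}, and we do not classify them. Second, we prove that resonances reach the first sheet for all non-exceptional multiplicities in type $A$, but only for generic multiplicities in the other types.

Several ideas are borrowed. The reduction to integrals over spheres comes from \cite{St05,HPPa,HPPb}. Equation \eqref{eq:schlafli} is a form of Schl\"afli's formula \cite{Ao77}, and \eqref{eq:feynman} is the usual link between one-loop Feynman integrals and non-Euclidean simplices \cite{DD98}. Formula \eqref{eq:var} is of Picard--Lefschetz type \cite{Ph11}. The residue we use is that of Jeffrey and Kirwan \cite{JK95}, in the form given by Brion and Vergne \cite{BV99}. Counting poles against zeros of a Plancherel density along affine subspaces goes back to the residue calculus of Heckman and Opdam \cite{HO97}. Lemma \ref{lem:tan} follows in type $A$ from Schur's Pfaffian identity, and is a relative of Herb's expansions over two-structures \cite{He98,EMR}. The passage from Harish-Chandra's integral to Horn's problem is as in \cite{Zu18,CMZ}.

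Section \ref{sec:prelim} fixes the notation, and section \ref{sec:spectrum} replaces the resolvent by an integral over spheres. Section \ref{sec:paths} continues this integral by means of a triangular system of differential equations. Section \ref{sec:vertices} computes the polar parts. The two halves of the main result are proved in sections \ref{sec:existence} and \ref{sec:absence}. Section \ref{sec:horn} deals with the $N$-body Hamiltonian, and section \ref{sec:residueops} with the residue operators.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{General notation}
Let $V$ be a Euclidean space of dimension $n\geq1$ with unit sphere $\Sph$. We extend the inner product bilinearly to $V_\C$ and put $Q(\lambda)=\ip\lambda\lambda$. The Hermitian norm is $|\lambda|$. The indicator function of $\Z$ is $1_\Z$.

\subsection{Analysis associated with a root system}
Let $\Sigma\subset V$ be a crystallographic root system spanning $V$, not necessarily reduced. Let $W$ be its Weyl group, $\Sigma^+$ a positive system and $V_+$ the open positive chamber. Fix a $W$-invariant function $m:\Sigma\to[0,\infty)$, extended by zero outside $\Sigma$. Put $\rho=\frac12\sum_{\Sigma^+}m_\beta\beta$ and $\delta(x)=\prod_{\Sigma^+}|2\sinh\ip\beta x|^{m_\beta}$. The shifted Heckman--Opdam Laplacian is
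\[
H=-\Delta-\sum_{\beta\in\Sigma^+}m_\beta\coth\ip\beta x\,\partial_\beta-|\rho|^2
\qquad\text{on }L^2(V,\delta\,dx)^W .
\]
Conjugation by $\delta^{1/2}$ turns it into \eqref{eq:CMS}.

The vectors $\alpha=\beta/|\beta|^2$ with $\beta\in\Sigma$ and $2\beta\notin\Sigma$ form a reduced root system $\Phi$ with Weyl group $W$. Throughout, $\alpha$ and $\beta$ are related in this way. Set
\[
a_\alpha=\frac{m_{\beta/2}}4+\frac12,\qquad b_\alpha=\frac{m_{\beta/2}}4+\frac{m_\beta}2 .
\]
Up to a constant, the Plancherel density $1/(c(\lambda)c(-\lambda))$ is
\[
\nu(\lambda)=\prod_{\alpha\in\Phi^+}\nu_\alpha(\ip\alpha\lambda),\qquad
\nu_\alpha(t)=\frac{\Gamma(a_\alpha+t)\Gamma(a_\alpha-t)\Gamma(b_\alpha+t)\Gamma(b_\alpha-t)}{\Gamma(2t)\Gamma(-2t)} .
\]

We use the following facts from \cite{HS94} and \cite[\S\S 6, 8, 9]{Op95}. The hypergeometric function $\varphi_\lambda(x)$ is entire and $W$-invariant in $\lambda\in V_\C$, and bounded for $\lambda\in iV$. It satisfies $\varphi_\lambda(0)=1$ and $H\varphi_\lambda=-Q(\lambda)\varphi_\lambda$. The transform $\hat f(\lambda)=\int_V f\varphi_{-\lambda}\delta\,dx$ maps $C_c^\infty(V)^W$ onto the $W$-invariant Paley--Wiener functions. Up to a positive constant, it extends to a unitary map onto $L^2(iV,\nu\,d\lambda)^W$, and it is inverted by integration against $\varphi_\lambda(x)\nu(\lambda)$. This fixes the self-adjoint realization of $H$. Dropping the constant, we get for $f\in C_c^\infty(V)^W$ and $s\notin(-\infty,0]$
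\begin{equation}\label{eq:R}
[R(s)f](x)=\int_V\frac{(\psi\nu)(i\lambda)}{|\lambda|^2+s}\,d\lambda,
\qquad \psi(\lambda)=\hat f(\lambda)\varphi_\lambda(x).
\end{equation}
We usually fix $f$ and $x$ and write $R(s)$ for this scalar function.

\subsection{The singularities of the Plancherel density}
The poles of $\nu_\alpha$ are real, nonzero, and of order at most two. For $t>\max(a_\alpha,b_\alpha)$, the order of the pole at $t$ is the $1$-periodic function
\begin{equation}\label{eq:o}
o_\alpha(t)=1_\Z(t-a_\alpha)+1_\Z(t-b_\alpha)-1_\Z(2t),
\end{equation}
where a negative order means a zero. Call $\alpha$ \emph{even} if $m_\beta$ and $m_{\beta/2}$ are even integers. This is equivalent to $\{a_\alpha,b_\alpha\}\equiv\{0,\frac12\}$ modulo $\Z$, hence to $o_\alpha\equiv0$. In this case $\nu_\alpha$ is entire. We put $\Lambda=\{\lambda\in V:\ip\alpha\lambda\in\Z\text{ for all }\alpha\in\Phi\}$.

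The \emph{singular hyperplanes} are the sets $\{\ip\alpha\lambda=c\}$, where $c$ is a pole of $\nu_\alpha$. Their nonempty intersections, including $V$ itself, are the \emph{flats}. The \emph{foot} of a flat is its point closest to $0$. The set
\[
\T=\{|\mu|^2:\ \mu\text{ is the foot of a flat}\}
\]
contains $0$ and has finitely many points in each bounded interval.

A \emph{linear factor} is a function $\ell(\lambda)=\ip{\alpha_\ell}\lambda-c_\ell$ with $\alpha_\ell\in V\setminus\{0\}$ and $c_\ell\in\R\setminus\{0\}$. For a product $D$ of linear factors, we define its flats, its feet and the finite set $\T(D)$ in the same way, from the zero sets of the factors. A set $B$ of linear factors is \emph{independent} if the $\alpha_\ell$ are linearly independent. We then write $\ell_B=\prod_{\ell\in B}\ell$.

\subsection{The Jeffrey--Kirwan residue}\label{sub:JK}
Let $P\subset V\setminus\{0\}$ be a finite spanning set. Let $\mathcal R$ be the ring of rational functions of $y\in V_\C$ with poles on the hyperplanes $\ip\alpha y=0$, $\alpha\in P$. Let $\mathcal S\subset\mathcal R$ be spanned by the fractions $\vartheta_B=\prod_{\alpha\in B}\ip\alpha y^{-1}$, where $B\subset P$ is a basis of $V$. We need three facts from \cite[Theorem 1, Lemma 2, Proposition 7]{BV99}.
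\begin{enumerate}
\item[(a)] If $D$ is a product of $K$ of the forms $\ip\alpha y$ and these span $V^*$, then $1/D$ is a linear combination of fractions $\prod_{\alpha\in B}\ip\alpha y^{-j_\alpha}$. Here $B$ is a basis taken from the factors of $D$, $j_\alpha\geq1$ and $\sum j_\alpha=K$.
\item[(b)] $\mathcal R$ is the direct sum of $\mathcal S$ and the span of the derivatives $\partial_v\phi$ with $v\in V$, $\phi\in\mathcal R$.
\item[(c)] The resulting projection $\Res:\mathcal R\to\mathcal S$ vanishes on homogeneous elements of degree other than $-n$, and on fractions whose denominators do not span $V^*$.
\end{enumerate}
By (c), $\Res$ extends to fractions whose numerators are power series.

Suppose that $P$ lies in an open half-space and that $\mu\in V$ lies in no proper subspace spanned by elements of $P$. Define a linear form on $\mathcal S$ by
\[
\JK_\mu(\vartheta_B)=\begin{cases}|\det B|^{-1}&\text{if $\mu$ lies in the cone spanned by $B$,}\\0&\text{otherwise.}\end{cases}
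\]
Each $\phi\in\mathcal R$ is the Laplace transform $\int e^{-\ip\xi y}S(\xi)\,d\xi$ of a unique tempered distribution $S$ supported in the cone spanned by $P$, and
\begin{equation}\label{eq:laplace}
S(\xi)=\JK_\mu\Res\big(e^{\ip\xi y}\phi(y)\big)\qquad\text{for $\xi$ near $\mu$.}
\end{equation}
Indeed, for the fractions in (a) this is a product of one-dimensional formulas. In particular, $\JK_\mu$ is well defined. If the denominator of $\phi$ does not span $V^*$, both sides vanish near $\mu$. These two kinds of fractions span $\mathcal R$.

\section{Extension across the spectrum}\label{sec:spectrum}

For $\phi$ holomorphic near $0\in V_\C$ and small $s>0$, set
\[
F_\phi(s)=\frac{d}{ds}\int_{\lambda\in V,\ |\lambda|^2<s}\phi(\lambda)\,d\lambda=\frac12\,s^{n/2-1}\int_{\Sph}\phi(\sqrt s\,\omega)\,d\omega .
\]
Clearly $F_{Q\phi}=sF_\phi$, and $F_\phi$ is unchanged when $\phi$ is composed with an orthogonal map. For a polynomial vector field $E$, the divergence theorem gives
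\begin{equation}\label{eq:div}
F_{\phi\cdot EQ}(s)=\int_0^sF_{\dv(\phi E)}(s')\,ds' .
\end{equation}
In particular,
\begin{equation}\label{eq:der}
F_{\partial_v\phi}=2\,\partial_sF_{\ip v\lambda\phi}\qquad(v\in V).
\end{equation}

\begin{pro}\label{pro:RF}
Let $\psi$ be as in \eqref{eq:R}. Then $F_{\psi\nu}$ extends holomorphically to the upper and lower half-planes. The function $R$ continues across $(-\infty,0)$ from either side, and
\begin{equation}\label{eq:RF}
R(se^{\mp2\pi i})=R(s)+2\pi(\mp i)^{n+1}F_{\psi\nu}(s)\qquad(\pm\Im s>0).
\end{equation}
\end{pro}

\begin{proof}
The function $G(s)=\frac12\int_\Sph(\psi\nu)(\sqrt s\,\omega)\,d\omega$ does not depend on the choice of the square root. The poles of the $\nu_\alpha$ are real and nonzero, so $G$ is holomorphic outside a half-line $[r,\infty)$ with $r>0$. In polar coordinates,
\[
R(s)=\int_0^\infty\frac{t^{n/2-1}G(-t)}{t+s}\,dt .
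\]
When $s$ crosses the negative axis into the half-plane $\pm\Im s>0$, the pole $t=-s$ crosses the contour. It contributes $\pm2\pi i\,(se^{\mp\pi i})^{n/2-1}G(s)$.
\end{proof}

We refer to $R(se^{-2\pi i})$ for $\Im s>0$, and to $F_{\psi\nu}$ on $\Im s>0$, as the \emph{first sheet}. In the variable $z$, this is the fourth quadrant.

By \eqref{eq:RF}, if $F_{\psi\nu}$ continues along all paths in $\C\setminus\T$, then so does $R$. Near a point $s_0>0$, each branch of $R$ is then the sum of the holomorphic function \eqref{eq:R} and a linear combination of branches of $F_{\psi\nu}$. Conversely, each branch of $F_{\psi\nu}$ is a multiple of the difference of two branches of $R$. It therefore suffices to study $F_{\psi\nu}$. When auxiliary functions have further singular points, we move the paths slightly so as to avoid them.

\section{Extension along arbitrary paths}\label{sec:paths}

A \emph{branch at $s_0>0$} is the multivalued function on a small punctured disk about $s_0$ obtained by continuation along a path ending in that disk. We call it \emph{admissible} if it has the form \eqref{eq:adm}. Its \emph{polar part}, denoted $\pp$, is then the principal part of $A_1$. This does not depend on the determinations of the square root and the logarithm. Its \emph{order} is the order of the pole of $A_1$, or $0$ if there is no pole. We call the branch \emph{mild} if $A_1$ is holomorphic and $A_2$ has at most a simple pole. A mild branch is $O(|s-s_0|^{-1/2})$ in sectors.

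Consider multiplication by a holomorphic function, and the operators
\[
F\mapsto\int^s\kappa(s-s')F(s')\,ds'\qquad(\kappa\text{ holomorphic}).
\]
Expanding in powers of $s'-s_0$ and integrating termwise, one sees that they preserve admissibility and mildness and do not increase the order. Differentiation preserves admissibility. It raises the order by at most one, and by exactly one if the order is positive.

\subsection{Simple fractions}
Let $B$ be an independent set of linear factors, and write $F_B=F_{1/\ell_B}$. Thus $F_\emptyset$ is a multiple of $s^{n/2-1}$. The foot of the common zero set of $B$ has the form $\mu_B=\sum_{\ell\in B}t_\ell\alpha_\ell$. Put $r_B=|\mu_B|^2$ and $p=(n-|B|)/2$. For $B'\subset B$, the point $\mu_{B'}$ is the orthogonal projection of $\mu_B$ on the span of the $\alpha_\ell$ with $\ell\in B'$.

\begin{lem}\label{lem:simple}
Let $B\neq\emptyset$. Then
\begin{equation}\label{eq:schlafli}
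(s-r_B)F_B(s)-\sum_{\ell\in B}t_\ell F_{B\setminus\ell}(s)=p\int_0^sF_B(s')\,ds' .
\end{equation}
The function $F_B$ continues along every path in $\C\setminus\T(\ell_B)$. Its branches at $s_0\neq r_B$ are mild. Each branch at $r_B$ is the sum of a holomorphic function and a constant multiple of
\[
(s-r_B)^{p-1}\log(s-r_B)\quad\text{if }p\in\{1,2,\dots\},\qquad (s-r_B)^{p-1}\quad\text{otherwise.}
\]
\end{lem}

\begin{proof}
The vector field $E=\lambda-\mu_B$ satisfies $\dv(E/\ell_B)=2p/\ell_B$ and $EQ=2(Q-r_B-\sum t_\ell\ell)$. So \eqref{eq:schlafli} follows from \eqref{eq:div}.

We argue by induction on $|B|$. The primitive $G=\int_0^sF_B$ solves
\[
(s-r_B)G'-pG=g,\qquad g=\sum t_\ell F_{B\setminus\ell},
\]
and all branches of $g$ are mild, since $|B\setminus\ell|<n$. Hence $G=(s-r_B)^p\int^s(s'-r_B)^{-p-1}g(s')\,ds'$ continues as claimed, and $G'=(pG+g)/(s-r_B)$ is mild at $s_0\neq r_B$.

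If $t_\ell\neq0$, then $r_{B'}<r_B$ for all $B'\subset B\setminus\ell$. So every branch of $g$ at $r_B$ is holomorphic, say $g=\sum g_j(s-r_B)^j$. Then
\[
G=\sum_{j\neq p}\frac{g_j}{j-p}(s-r_B)^j+C(s-r_B)^p+g_p(s-r_B)^p\log(s-r_B),
\]
where the last term is present only if $p\in\Z$. It remains to differentiate.
\end{proof}

\subsection{General fractions}

\begin{pro}\label{pro:general}
Let $D$ be a product of $K$ linear factors, let $M>0$, and let $g$ be holomorphic on the ball $\Omega=\{|\lambda|<3^{K+1}M\}$. Then $F_{g/D}$ continues along every path in $\{|s|<M^2\}\setminus\T(D)$. For $0<s_0<M^2$, its branches at $s_0$ have the following properties.
\begin{enumerate}
\item They are admissible of order at most $K$.
\item They are meromorphic if no flat of $D$ of positive dimension is at distance $\sqrt{s_0}$ from $0$.
\item They are mild if $D=\ell_B$ with $B$ independent and $|B|<n$.
\end{enumerate}
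\end{pro}

\begin{proof}
We use induction on $K$, the case $K=0$ being clear. Put $M_1=3^KM$. Let $I$ be the ideal generated by the factors of $D$ in the ring of holomorphic functions on $\{|\lambda|<M_1\}$. By induction, the assertions hold for numerators in $I$.

If the factors have no common zero, then $1\in I$. Otherwise, let $\mu$ be the foot of their common zero set and $U$ the span of the $\alpha_\ell$. Since $\mu\in U$, the function $\ip\mu\lambda-|\mu|^2$ is a linear combination of the factors. If $|\mu|\geq M_1$, it has no zero on $\{|\lambda|<M_1\}$, and again $1\in I$.

Suppose that $|\mu|<M_1$, and let $\lambda''$ be the component of $\lambda$ in $U^\perp_\C$. By Taylor's formula, $g(\lambda)-g(\mu+\lambda'')\in I$. So we may replace $g$ by $g(\mu+\lambda'')$, and then by its average over the orthogonal group of $U^\perp$. This average is a series $\sum g_jQ(\lambda'')^j$ with radius of convergence at least $4M_1^2$. Let $p=\frac12\dim U^\perp$. Formula \eqref{eq:div} with $E=\lambda''$ gives
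\[
F_{Q(\lambda'')^{j+1}/D}=(p+j)\int_0^sF_{Q(\lambda'')^j/D}\,ds' .
\]
We are therefore reduced to the function
\begin{equation}\label{eq:volterra}
g_0F_{1/D}(s)+\int_0^s\kappa(s-s')F_{1/D}(s')\,ds',\qquad
\kappa(t)=\sum_{j\geq1}g_j\frac{p(p+1)\cdots(p+j-1)}{(j-1)!}\,t^{j-1}.
\end{equation}
The kernel $\kappa$ is holomorphic for $|t|<2M^2$. In the situation of (2), either $U=V$ and $\kappa=0$, or $s_0\notin\T(D)$. Hence in all cases it suffices to treat $F_{1/D}$.

By fact (a) of \ref{sub:JK}, applied in $U$, we may assume that $D=\prod_{\ell\in B}\ell^{j_\ell}$ with $B$ independent. If all $j_\ell=1$, as in (3), Lemma \ref{lem:simple} applies. If some $j_\ell\geq2$, then $1/D=\partial_v(\ell/D)$ for a suitable $v\in V$. We conclude by \eqref{eq:der} and induction.
\end{proof}

\begin{lem}\label{lem:support}
In the setting of Proposition \ref{pro:general}, let $Z$ be the set of feet $\mu$ of $D$ with $|\mu|^2=s_0$. There is an integer $j_0$, independent of $g$, such that $\pp F_{g/D}=0$ on every branch at $s_0$ whenever $g$ vanishes to order $j_0$ on $Z$.
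\end{lem}

\begin{proof}
Call a polynomial vector field $E$ tangent if $\ell$ divides $E\ell$ for each factor $\ell$ of $D$. Let $J$ be the polynomial ideal generated by the $EQ$ with $E$ tangent.

The zeros of $J$ are feet. Indeed, let $\lambda_0\in V_\C$, and let $L$ be the flat defined by the factors vanishing at $\lambda_0$. If $\lambda_0$ is not the foot of $L$, there is $v$ parallel to $L$ with $\ip v{\lambda_0}\neq0$. Then $E=\big(\prod_{\ell(\lambda_0)\neq0}\ell\big)\partial_v$ is tangent, and $EQ(\lambda_0)\neq0$.

We claim that $F_{g/D}$ has order at most $K-j$ if $g\in J^{2j}\mathcal O(\Omega)$ and $0\leq j\leq K$. For $j\geq1$, write $g=\sum g_iE_iQ$ with $E_i$ tangent and $g_i\in J^{2j-1}\mathcal O(\Omega)$. By \eqref{eq:div},
\[
\partial_sF_{g/D}=F_{\tilde g/D},\qquad \tilde g=D\sum\dv(g_iE_i/D)\in J^{2j-2}\mathcal O(\Omega).
\]
The claim follows by induction on $j$.

Since $F_{Q\phi}=sF_\phi$, the polar part vanishes for $g$ in the ideal generated by $J^{2K}$ and $(Q-s_0)^K$. The zeros of this ideal lie in $Z$. By the Nullstellensatz and Cartan's Theorem B, it contains every $g\in\mathcal O(\Omega)$ vanishing to a fixed high order on $Z$.
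\end{proof}

\subsection{Extension of the resolvent}

\begin{thm}\label{thm:cont}
Let $\psi$ be entire. Then $F_{\psi\nu}$ continues along every path in $\C\setminus\T$, and all its branches at $s_0>0$ are admissible. They are meromorphic if no flat of positive dimension is at distance $\sqrt{s_0}$ from $0$. The same holds for $[R(s)f](x)$.

For a path $\gamma$ ending near $s_0$, the polar part of the corresponding branch is
\begin{equation}\label{eq:Pi}
\pp F_{\psi\nu}=\sum_\mu\Pi_{\gamma,\mu}(\psi).
\end{equation}
Here $\mu$ runs over the feet with $|\mu|^2=s_0$, and $\Pi_{\gamma,\mu}(\psi)$ depends linearly on a finite jet of $\psi$ at $\mu$. In particular, the coefficients of the polar parts of the resolvent are operators of finite rank on $C_c^\infty(V)^W$. The point $s_0$ is a resonance if and only if some $\Pi_{\gamma,\mu}$ is nonzero.
\end{thm}

\begin{proof}
Let $K=2|\Phi^+|$ and fix $M$. On any disk, $\nu_\alpha$ is the sum of finitely many principal parts of order at most two and a holomorphic function. Multiplying out, we write $\nu$ on $\Omega$ as a finite sum of fractions $g/D$. Each $D$ has at most $K$ factors, and these define singular hyperplanes. As $M$ is arbitrary, all assertions but the last follow from Propositions \ref{pro:RF} and \ref{pro:general} and Lemma \ref{lem:support}.

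Suppose that some $\Pi_{\gamma,\mu}$ is nonzero. Choose a $W$-invariant Paley--Wiener function $\psi_0$ that vanishes at none of the feet in \eqref{eq:Pi}. By interpolation, the map $g\mapsto\pp F_{g\psi_0\nu}$ is nonzero on polynomials. It is $W$-invariant, so it is nonzero on some $W$-invariant polynomial $g$. Now take $\hat f=g\psi_0$ and $x=0$. The converse is clear.
\end{proof}

A foot $\mu$ is \emph{resonant} if $\Pi_{\gamma,\mu}\neq0$ for some $\gamma$. It is \emph{resonant on the first sheet} if this holds for a path in the upper half-plane. Both properties are $W$-invariant. We denote by $\mathcal N(r)$ the number of $W$-orbits of resonant parameters with $|\mu|\leq r$.

\section{Vertices and residues}\label{sec:vertices}

For $\mu\in V_+$, let $j_\alpha$ be the order of the pole of $\nu_\alpha$ at $\ip\alpha\mu$, and let $P=\{\alpha\in\Phi^+:j_\alpha>0\}$. Near $\mu$ we have
\[
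\nu(\mu+y)=u(\mu+y)\,h_\mu(y),\qquad h_\mu(y)=\prod_{\alpha\in\Phi^+}\ip\alpha y^{-j_\alpha},
\]
with $u$ holomorphic and $u(\mu)\neq0$. We call $\mu$ a \emph{vertex} if $P$ spans $V$. A vertex is \emph{regular} if it lies in no proper subspace spanned by elements of $P$. It is \emph{generic} if its orthogonal projections on distinct subspaces spanned by subsets of $P$ have distinct lengths. Generic vertices are regular.

For a vertex $\mu$ we use the notation of \ref{sub:JK} with $y=\lambda-\mu$, and we set
\[
s_0=|\mu|^2,\qquad d=\sum_{\alpha\in\Phi^+}j_\alpha-n,\qquad \cV_\mu(\xi)=\Res\big(e^{\ip\xi y}h_\mu(y)\big).
\]
Thus $\cV_\mu$ is a homogeneous polynomial of degree $d$ with values in $\mathcal S$. It is zero if $d<0$. For $g$ holomorphic near $\mu$,
\begin{equation}\label{eq:Vder}
\Res\big(g(\mu+y)h_\mu(y)\big)=\big(\cV_\mu(\partial)g\big)(\mu),
\end{equation}
since this holds for exponentials.

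\subsection{The polar part at a regular vertex}
Let $\gamma$ be a path ending near $s_0$. By Lemma \ref{lem:simple}, for $\vartheta\in\mathcal S$ the corresponding branch of $F_\vartheta$ is meromorphic at $s_0$, with at most a simple pole. Let $\eps_\gamma(\vartheta)$ be its residue.

\begin{pro}\label{pro:polar}
If $\mu$ is a regular vertex, then
\begin{equation}\label{eq:polar}
\Pi_{\gamma,\mu}(\psi)=\eps_\gamma\Res\frac{\psi\nu}{s-Q}
=\sum_{j=0}^{d}\frac{\eps_\gamma\Res\big((Q-s_0)^j\psi\nu\big)}{(s-s_0)^{j+1}} .
\end{equation}
\end{pro}

\begin{proof}
Multiply $\psi$ by a polynomial that equals $1$ to high order at $\mu$, and that vanishes to high order at the other feet in \eqref{eq:Pi} and on all singular hyperplanes meeting $\Omega$ and missing $\mu$. This changes neither side of \eqref{eq:polar}. Now $\psi\nu=g/D$ on $\Omega$, where $D$ is a product of factors $\ip\alpha{\lambda-\mu}$ with $\alpha\in P$, and the left side is $\pp F_{g/D}$. By regularity, $\mu$ is the only foot of $D$ of norm $|\mu|$. Lemma \ref{lem:support} allows us to replace $g$ by a Taylor polynomial.

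It remains to show that, for $\phi=g/D\in\mathcal R$, the branch of $F_\phi$ is meromorphic at $s_0$ with polar part $\Pi(\phi)=\eps_\gamma\Res(\phi/(s-Q))$. We use induction on $\deg D$. If the factors of $D$ do not span, then $s_0\notin\T(D)$ and $\Pi(\phi)=0$. If they span, then $g-g(\mu)$ lies in the ideal they generate, so we may assume $g=1$. By fact (a) of \ref{sub:JK}, we may further assume that $\phi=\vartheta_B$, or that $\phi=\partial_v\phi_1$ where $\phi_1$ has a denominator of lower degree. The first case is the definition of $\eps_\gamma$. In the second case, since $\Res$ vanishes on derivatives,
\[
\Pi(\partial_v\phi_1)=-2\,\eps_\gamma\Res\frac{\ip v\lambda\phi_1}{(s-Q)^2}=2\,\partial_s\Pi(\ip v\lambda\phi_1).
\]
Comparison with \eqref{eq:der} completes the induction.
\end{proof}

\subsection{The first sheet}

\begin{lem}\label{lem:first}
Let $\mu$ be a regular vertex. On the first sheet, $\eps_\gamma=(-2\pi i)^{n-1}\JK_\mu$.
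\end{lem}

\begin{proof}
For $n=1$ this is immediate from the definition of $F_\phi$. Let $n\geq2$. Let $B\subset P$ be a basis, and let $\Sph_B$ be the set of unit vectors in the cone spanned by $B$. Since $\mu\in V_+$, we have $\ip\eta\mu>0$ on $\Sph_B$. For small $\lambda$, integrating $e^{-\ip\xi{\mu-\lambda}}$ over the cone gives
\[
\vartheta_B(\lambda-\mu)=\frac{(-1)^n(n-1)!}{|\det B|}\int_{\Sph_B}\ip\eta{\mu-\lambda}^{-n}\,d\eta .
\]
The Poisson kernel of real hyperbolic space has mean one, that is,
\[
\int_\Sph\big(a-\sqrt s\,\ip\eta\omega\big)^{1-n}d\omega=|\Sph|\,(a^2-s)^{(1-n)/2}\qquad(a>\sqrt s).
\]
Differentiating in $a$ and setting $a=\ip\eta\mu$, we obtain
\begin{equation}\label{eq:feynman}
F_{\vartheta_B}(s)=\frac{(-1)^n(n-1)!\,|\Sph|}{2|\det B|}\,s^{n/2-1}\int_{\Sph_B}\frac{\ip\eta\mu\,d\eta}{(\ip\eta\mu^2-s)^{(n+1)/2}} .
\end{equation}
This remains valid for $\Im s>0$.

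If $\mu/|\mu|\notin\Sph_B$, the integral extends holomorphically to $s_0$. Otherwise, $\mu/|\mu|$ is an interior point of $\Sph_B$ by regularity. Up to a function holomorphic at $s_0$, we may then replace $\Sph_B$ by the hemisphere $\ip\eta\mu>0$. Projecting on the unit ball $\mathbb B$ of $\mu^\perp$, the integral becomes
\[
|\mu|\int_{\mathbb B}\frac{dw}{(s_0-s-s_0|w|^2)^{(n+1)/2}}=\frac{|\mu|\,|\mathbb B|}{(s_0-s)\,(se^{-\pi i})^{(n-1)/2}} .
\]
Since $(n-1)!\,|\Sph|\,|\mathbb B|=2(2\pi)^{n-1}$, the residue of \eqref{eq:feynman} is $(-2\pi i)^{n-1}/|\det B|$.
\end{proof}

\subsection{The other sheets}

\begin{lem}\label{lem:span}
If $\mu$ is a generic vertex, the forms $\eps_\gamma$ span the dual of $\mathcal S$.
\end{lem}

\begin{proof}
We prove the following by induction on $n$. Let $P$ be any finite spanning set of pairwise non-proportional vectors, and let $\mu\in V$ satisfy the genericity condition for $P$. Then, for $0\neq\vartheta\in\mathcal S$, some branch of $F_\vartheta$ has a pole at $|\mu|^2$. For $n=1$ this is clear.

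Let $n\geq2$. The function $\vartheta$ has a simple pole along some hyperplane $\ell_0=\ip{\alpha_0}{\lambda-\mu}=0$. Regard this hyperplane as a Euclidean space $V^0$ with origin at its foot $\mu_0$, and let $r_0=|\mu_0|^2>0$. Denote by $F^0$ the transform $F$ for $V^0$. The restriction $\vartheta^0$ of $\ell_0\vartheta$ to $V^0$ is nonzero. It belongs to the space $\mathcal S$ of the projected set $P\setminus\alpha_0$. The point $\mu$ is still generic in $V^0$, because the squared lengths of the relevant projections all decrease by $r_0$.

For $s$ slightly larger than $r_0$, continue a function to $s$ through the upper half-plane. Let $\Var$ denote its change after one further turn about $r_0$. Let $B$ be an independent set of factors $\ip\alpha{\lambda-\mu}$ with $\alpha\in P$. If $\ell_0\notin B$, then $r_0\notin\T(\ell_B)$ by genericity, so $\Var F_B=0$. We claim that there is a constant $C\neq0$, independent of $B$, such that
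\begin{equation}\label{eq:var}
\Var F_B(s)=C\,F^0_{B\setminus\ell_0}(s-r_0)\qquad\text{if }\ell_0\in B .
\end{equation}

For $B=\{\ell_0\}$, Lemma \ref{lem:simple} gives \eqref{eq:var} with some constant $C$, and $C=0$ only if $F_B$ is holomorphic at $r_0$. But
\[
s^{1-n/2}F_B(s)=-\frac12\sum_{j\geq0}\frac{s^j}{\ip{\alpha_0}\mu^{2j+1}}\int_\Sph\ip{\alpha_0}\omega^{2j}\,d\omega
\]
has coefficients of one sign and radius of convergence $r_0$. By Pringsheim's theorem, it is singular at $r_0$.

Now let $|B|\geq2$, and assume \eqref{eq:var} for smaller sets. We have $r_B\neq r_0$, so $F_B$ is mild at $r_0$ and hence integrable there. Applying $\Var$ to \eqref{eq:schlafli} gives
\[
(s-r_B)\Var F_B(s)-C\sum_{\ell\in B\setminus\ell_0}t_\ell F^0_{B\setminus\{\ell_0,\ell\}}(s-r_0)=p\int_{r_0}^s\Var F_B(s')\,ds' .
\]
For the set $B\setminus\ell_0$ in $V^0$, the numbers $p$ and $t_\ell$ are the same, and $r_B$ becomes $r_B-r_0$. So, by \eqref{eq:schlafli} in $V^0$, the right side of \eqref{eq:var} satisfies the same equation as $\Var F_B$. The integral from $r_0$ of their difference solves $(s-r_B)G'=pG$ with $G(r_0)=0$, and therefore vanishes. This proves \eqref{eq:var}.

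By linearity, $\Var F_\vartheta(s)=C\,F^0_{\vartheta^0}(s-r_0)$. By induction, some continuation of the right side has a pole at $|\mu|^2$. This continuation is the difference of two branches of $F_\vartheta$, so one of them has a pole.
\end{proof}

\begin{rem}
The form $\eps_\gamma$ does depend on the sheet. For $n=2$ and $\ell_j=\lambda_j-c_j$ with $0<c_1<c_2$, formula \eqref{eq:schlafli} gives
\[
F_B(s)=\frac{\pi}{c_1^2+c_2^2-s}\Big(\frac{c_1}{\sqrt{c_2^2-s}}+\frac{c_2}{\sqrt{c_1^2-s}}\Big).
\]
The pole disappears when exactly one square root changes sign. For products of two spaces of rank one we thus find the same set of resonances as \cite{HPPb}, but not the independence of the sheet stated in the last section of that paper.
\end{rem}

\subsection{Location and counting of the resonances}
Call a coset $\mu+\Lambda\subset V$ \emph{resonant} if the roots $\alpha\in\Phi^+$ with $o_\alpha(\ip\alpha\mu)>0$ span $V$ and
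\begin{equation}\label{eq:coset}
\Res\Big(g(y)\prod_{\alpha\in\Phi^+}\ip\alpha y^{-o_\alpha(\ip\alpha\mu)}\Big)\neq0\quad\text{for some polynomial }g .
\end{equation}
By \eqref{eq:o}, the spanning condition leaves only finitely many cosets. Let $\mathsf n$ be the number of resonant ones.

\begin{thm}\label{thm:location}
Let $\mu$ be a regular vertex.
\begin{enumerate}
\item The pole of $\Pi_{\gamma,\mu}$ has order at most $d+1$. The coefficient of $(s-s_0)^{-d-1}$ is
\[
2^d\,d!\;u(\mu)\,\eps_\gamma(\cV_\mu(\mu))\,\psi(\mu)\qquad(d\geq0).
\]
\item The point $\mu$ contributes $(-2\pi)^n\JK_\mu\Res\big(\psi\nu/(s-Q)\big)$ to the polar part of $R$ on the first sheet. It is resonant on the first sheet if and only if $\JK_\mu\circ\cV_\mu\neq0$.
\item If $\mu$ is generic, it is resonant if and only if $\cV_\mu\neq0$.
\end{enumerate}
All but $O(r^{n-1})$ of the feet of norm at most $r$ are $W$-conjugate to generic vertices, and
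\begin{equation}\label{eq:weyl}
\mathcal N(r)=\frac{\mathsf n\,|\Sph|}{n\,|W|\operatorname{vol}(V/\Lambda)}\,r^n+O(r^{n-1}).
\end{equation}
\end{thm}

\begin{proof}
Since $Q-s_0=2\ip\mu y+Q(y)$, part (1) follows from \eqref{eq:polar}. By \eqref{eq:Vder} and \eqref{eq:polar}, we have $\Pi_{\gamma,\mu}\neq0$ if and only if $\eps_\gamma\circ\cV_\mu\neq0$. So (2) follows from Lemma \ref{lem:first} and \eqref{eq:RF}, and (3) from Lemma \ref{lem:span}.

The ball of radius $r$ meets $O(r)$ singular hyperplanes, hence $O(r^{n-1})$ flats of positive dimension. The flats of dimension zero lie in finitely many cosets of $\Lambda$. In the closed positive chamber, discard those with $\ip\alpha\mu\leq\max(a_\alpha,b_\alpha)$ for some $\alpha\in\Phi^+$, and those that are not generic. The discarded points lie in finitely many slabs and quadrics, so there are $O(r^{n-1})$ of them. For the others, $j_\alpha=o_\alpha(\ip\alpha\mu)$. By (3), they are resonant exactly when their coset is. Counting the points of these cosets in the chamber gives \eqref{eq:weyl}.
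\end{proof}

\section{Non-exceptional multiplicities: existence of resonances}\label{sec:existence}

From now on $\Sigma$ is irreducible. Let $\Psi\subset\Phi$ be a root subsystem without even roots. Let $U$ be its span, $W(\Psi)$ its Weyl group acting on $U$, and $\Psi^+=\Psi\cap\Phi^+$. We call $\Psi$ \emph{good} if there are a point $\mu\in U$ and a complete flag $0=U_0\subset U_1\subset\dots\subset U_{\dim U}=U$ such that
\begin{equation}\label{eq:flag}
p_j:=\sum_{\alpha\in\Psi^+\cap(U_j\setminus U_{j-1})}o_\alpha(\ip\alpha\mu)\geq1\qquad(1\leq j\leq\dim U).
\end{equation}
The empty system is good. An orthogonal sum of good systems is good: add the points and concatenate the flags. Set
\[
q_\alpha=e^{\pi i(m_\beta+m_{\beta/2})},\qquad q(\xi)=\prod_{\alpha\in\Psi^+}q_\alpha^{\,\sgn\ip\alpha\xi}\quad(\xi\in U).
\]

\begin{lem}\label{lem:step}
Let $0\neq\xi\in U$ have integral inner products with $\Psi$. Suppose that $\Psi_1=\Psi\cap\xi^\perp$ is good of rank $\dim U-1$, and that $q(\xi)\neq1$. Then $\Psi$ is good.
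\end{lem}

\begin{proof}
The $1$-periodic function
\[
w_\alpha(t)=\frac{\sin2\pi t}{\sin\pi(t-a_\alpha)\,\sin\pi(t-b_\alpha)}
\]
has only real zeros and poles, and its pole order at $t$ is $o_\alpha(t)$. As $\Im t\to\pm\infty$, it tends to $\mp2i\,e^{\mp\pi i(a_\alpha+b_\alpha)}$. Hence $w_\alpha(-i\infty)/w_\alpha(+i\infty)=q_\alpha$.

Let $\mu_1$ be a point as in \eqref{eq:flag} for $\Psi_1$, and put
\[
w(t)=\prod_{\alpha\in\Psi^+\setminus\Psi_1}w_\alpha(\ip\alpha{\mu_1+t\xi}).
\]
This function is periodic, with finite nonzero limits at $\mp i\infty$ whose ratio is $q(\xi)\neq1$. By Liouville's theorem it has a pole $t_0$, which is real. Take $\mu=\mu_1+t_0\xi$, and append $U$ to the flag of $\Psi_1$.
\end{proof}

\begin{lem}\label{lem:good}
The system $\Psi$ is good if $-1\in W(\Psi)$. It is also good if $q_\alpha^2\neq1$ for all $\alpha\in\Psi$.
\end{lem}

\begin{proof}
Both statements are proved by induction on the rank. We use that the reflection $s_\theta$ in a simple root $\theta$ of $\Psi$ permutes $\Psi^+\setminus\{\theta\}$ and preserves the numbers $q_\alpha$.

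Suppose that $-1\in W(\Psi)$. We may assume that $\Psi$ is irreducible. In rank one, $o_\alpha$ is nonzero and has sum zero over a period, so it takes a positive value. In higher rank, $\Psi$ has two distinct simple roots that are not orthogonal. The roots $\beta$ with $\beta/2\in\Sigma$ are mutually orthogonal or proportional. Hence one of these two simple roots, say $\theta$, has $m_{\beta/2}=0$. As $\theta$ is not even, $q_\theta\neq1$. Take $\xi=2\theta/|\theta|^2$. The factors of $q(\xi)$ with $\alpha\neq\theta$ cancel in pairs or equal $1$, so $q(\xi)=q_\theta$. The element $-s_\theta$ of $W(\Psi)$ fixes $\xi$. It therefore lies in the group generated by the reflections of $\Psi_1=\Psi\cap\xi^\perp$, and it acts as $-1$ on $U\cap\xi^\perp$. So $\Psi_1$ has corank one and is good by induction. Lemma \ref{lem:step} applies.

Suppose that all $q_\alpha^2\neq1$. Let $\theta$ be a simple root and $\xi$ the corresponding fundamental coweight. The subsystems orthogonal to $\xi$ and to $s_\theta\xi$ have corank one, and they are good by induction. Since $q(s_\theta\xi)=q(\xi)\,q_\theta^{-2}$, Lemma \ref{lem:step} applies to $\xi$ or to $s_\theta\xi$.
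\end{proof}

Let now $\Psi$ be the set of all roots in $\Phi$ that are not even. It is $W$-stable, so it is empty or spans $V$. There are three cases:
\begin{enumerate}
\item[(I)] $\Psi$ is empty;
\item[(II)] $\Psi$ spans $V$ and $-1\in W(\Psi)$;
\item[(III)] $\Psi$ spans $V$ and $-1\notin W(\Psi)$.
\end{enumerate}
In case (III), $\Psi$ is a single $W$-orbit. Otherwise $\Psi=\Phi$ would have two root lengths, and $-1$ would lie in $W$. Moreover, $\Psi$ contains no orthogonal basis of $V$. So it contains two roots that are neither orthogonal nor proportional, and hence $\beta/2\notin\Sigma$ on this orbit. Thus all multiplicities are even integers, except for the common value $m_\Psi$ on the orbit.

If $m$ is integer valued, then $W_{\rm odd}$ is generated by the reflections of $\Psi$. Therefore $(\Sigma,m)$ is exceptional precisely in case (I), and in case (III) when $m_\Psi$ is an odd integer.

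\begin{thm}\label{thm:existence}
Suppose that $\Sigma$ is irreducible and $(\Sigma,m)$ is not exceptional. Then $H$ has infinitely many resonances, and $\mathcal N(r)=cr^n+O(r^{n-1})$ with $c>0$.
\end{thm}

\begin{proof}
We are in case (II), or in case (III) with $m_\Psi\notin\Z$. By Lemma \ref{lem:good}, $\Psi$ is good. Take $\mu$ and a flag as in \eqref{eq:flag}. Choose linear coordinates such that $y_1,\dots,y_j$ span the forms $\ip vy$ with $v\in U_j$.

Consider Laurent expansions in the region $0<|y_1|\ll\dots\ll|y_n|$. For $\alpha\in U_j\setminus U_{j-1}$, the form $\ip\alpha y$ is $y_j$ times an invertible power series in the ratios $y_i/y_{i+1}$. With $g=\prod y_j^{p_j-1}$, the fraction in \eqref{eq:coset} is therefore $(y_1\cdots y_n)^{-1}$ times such a series. So its coefficient of $(y_1\cdots y_n)^{-1}$ is nonzero. This coefficient vanishes on derivatives, and \eqref{eq:coset} follows from fact (b) of \ref{sub:JK}. Hence $\mathsf n\geq1$ in \eqref{eq:weyl}.
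\end{proof}

\section{Exceptional multiplicities: absence of resonances}\label{sec:absence}

For a set $B$ of roots, put $T_B(\lambda)=\prod_{\alpha\in B}\tan\pi\ip\alpha\lambda$.

\begin{lem}\label{lem:tan}
Let $\Psi$ be a crystallographic root system whose roots all have the same length. Then $T_{\Psi^+}$ is a linear combination of the functions $T_B$, where $B$ runs over the sets of mutually orthogonal positive roots.
\end{lem}

\begin{proof}
Let $\mathcal E(\Psi)$ be the span of $T_{\Psi^+}$ and these $T_B$, including $T_\emptyset=1$. Let $\theta\in\Psi^+$ and $\Psi_\theta=\Psi\cap\theta^\perp$. For $h\in\mathcal E(\Psi)$, we claim that $h(\lambda)\cot\pi\ip\theta\lambda$ agrees on all the hyperplanes $\ip\theta\lambda\in\frac12+\Z$ with one element $\mathsf r_\theta h$ of $\mathcal E(\Psi_\theta)$. Such an element is unique, being constant in the direction $\theta$.

Clearly $\mathsf r_\theta T_B$ is $T_{B\setminus\theta}$ if $\theta\in B$, and $0$ otherwise. Up to sign, the roots that are neither orthogonal nor proportional to $\theta$ are those with $2\ip\alpha\theta=|\theta|^2$. These come in pairs $\{\alpha,\theta-\alpha\}$, and on the hyperplanes in question
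\[
\tan\pi\ip\alpha\lambda\,\tan\pi\ip{\theta-\alpha}\lambda=1 .
\]
So $\mathsf r_\theta T_{\Psi^+}=\pm T_{\Psi_\theta^+}$, and the claim holds.

Two orthogonal roots $\theta,\theta'$ span a plane containing no other positive root. Hence the function $h\cot\pi\ip\theta\lambda\cot\pi\ip{\theta'}\lambda$ is holomorphic at the generic points of the intersection of two corresponding hyperplanes. It follows that $\mathsf r_\theta\mathsf r_{\theta'}=\mathsf r_{\theta'}\mathsf r_\theta$. So $\mathsf r_B=\prod_{\theta\in B}\mathsf r_\theta$ is well defined for every orthogonal set $B$.

If $\mathsf r_\theta h=0$ for all $\theta$, then $h$ is entire. On each complex line in the direction of a regular coweight, $h$ is periodic with finite limits at $\pm i\infty$. Hence $h$ is constant.

Now let $h\neq0$, and let $j$ be the largest size of an orthogonal set $B$ with $\mathsf r_Bh\neq0$. By the previous paragraph, applied to $\Psi\cap B^\perp$, the function $\mathsf r_Bh$ is a constant $c_B$ whenever $|B|=j$. Then $h-\sum_{|B|=j}c_BT_B$ is annihilated by all $\mathsf r_B$ with $|B|\geq j$. The lemma follows by induction on $j$.
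\end{proof}

\begin{thm}\label{thm:absence}
Suppose that $\Sigma$ is irreducible and $(\Sigma,m)$ is exceptional. Then every branch of the resolvent at every $s_0>0$ is mild. In particular, $H$ has no resonance on any sheet.
\end{thm}

\begin{proof}
In case (I), $\nu$ is entire. In case (III) with $m_\Psi$ odd, the duplication and reflection formulas show that $\nu_\alpha(t)$ is a polynomial times $\tan\pi t$ for $\alpha\in\Psi$. So $\nu$ is an entire function times $T_{\Psi^+}$. An orthogonal subset of $\Psi$ has fewer than $n$ elements, and the poles of the tangent are simple. By Lemma \ref{lem:tan}, on any ball $\psi\nu$ is therefore a finite sum of fractions $g/\ell_B$, with $g$ holomorphic, $B$ independent and $|B|<n$. Now apply Proposition \ref{pro:general}(3).
\end{proof}

\begin{cor}\label{cor:sym}
Let $\mathsf X=\mathrm G/\mathrm K$ be an irreducible Riemannian symmetric space of the noncompact type. The resolvent of its shifted Laplacian, applied to $C_c^\infty(\mathsf X)$, continues along every path in $\C\setminus\T$ with admissible branches. It has resonances if and only if $\rank\mathrm G=\rank\mathrm K$.
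\end{cor}

\begin{proof}
Formula \eqref{eq:R} holds on $\mathsf X$ with the entire function $\psi(\lambda)=(f\times\varphi_\lambda)(x)$, see \cite{HP09}. For $\mathrm K$-invariant $f$ it gives the resolvent of $H$. By Theorems \ref{thm:cont}, \ref{thm:existence} and \ref{thm:absence}, the continuation exists, and it has resonances exactly when $-1\in W_{\rm odd}$.

Take a maximally split Cartan subalgebra. Complex conjugation permutes the $m_\beta$ roots restricting to $\beta$, and it fixes at most one of them, which is then a real root. So the restricted roots of odd multiplicity are exactly the real roots. The Weyl group of the real roots contains $-1$ if and only if there are $n$ strongly orthogonal real roots. By the classification of Cartan subalgebras \cite{Su59}, this means that $\mathrm G$ has a compact Cartan subgroup.
\end{proof}

\section{The $N$-body Hamiltonian: resonances on the first sheet}\label{sec:horn}

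Let $V=\{\lambda\in\R^N:\sum\lambda_i=0\}$, $\Sigma=\{\frac12(e_i-e_j)\}$ and $m=2k\geq0$. Then $H$ is conjugate to \eqref{eq:Nbody} and $\Phi=\{e_i-e_j\}$. Up to a constant,
\[
\nu_\alpha(t)=\frac{\Gamma(k+t)\Gamma(k-t)}{\Gamma(t)\Gamma(-t)} .
\]
Let $N\geq3$. If $2k\in\Z$, there are no resonances by Theorem \ref{thm:absence}. We assume that $2k\notin\Z$.

Fix a decomposition $N=n_1+n_2+n_3$ with $1\leq n_1,n_3\leq n_2\leq n_1+n_3$, and split vectors accordingly as $\mu=(\mu',\mu'',\mu''')$. Let $\mathcal L$ be the set of $\mu\in V$ such that $\mu_i-\mu_{i+1}\geq k$ for all $i$ and, for some $t\in\R$,
\[
\mu'\in(t+k+\Z)^{n_1},\qquad\mu''\in(t+\Z)^{n_2},\qquad\mu'''\in(t-k+\Z)^{n_3}.
\]
This is the intersection of a coset of $\Lambda$ with a translate of $\overline{V_+}$. Since $2k\notin\Z$, the roots joining the first and third blocks contribute neither poles nor zeros. So each $\mu\in\mathcal L$ is a vertex, with
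\begin{equation}\label{eq:hHorn}
h_\mu(y)=\frac{\varpi(y)}{\prod_{i,j}(y'_i-y''_j)\,\prod_{j,l}(y''_j-y'''_l)}\,,
\end{equation}
where $\varpi$ is the product of the positive roots within the three blocks.

\begin{thm}\label{thm:horn}
Let $N\geq3$ and $2k\notin\Z$.
\begin{enumerate}
\item A regular vertex $\mu\in\mathcal L$ is resonant on the first sheet if and only if $\mu'\geq0\geq\mu'''$ entrywise and there are three Hermitian $n_2\times n_2$ matrices with sum zero and spectra
\[
(\mu',0,\dots,0),\qquad\mu'',\qquad(0,\dots,0,\mu''').
\]
\item Let $b=\lceil N/3\rceil$. There is $c>0$ such that, for large $r$, at least $cr^{N-1}$ points $\mu\in V_+$ with $|\mu|\leq r$ are resonant on the first sheet, with a pole of order exactly
\[
1+\tfrac12(b-1)(b-2).
\]
\end{enumerate}
\end{thm}

By \cite{Kl98,KT99}, the existence of the matrices in (1) is equivalent to Horn's inequalities.

\begin{proof}
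Let $\mathcal M$ be the space of pairs $(X,Y)$ of complex matrices of sizes $n_1\times n_2$ and $n_2\times n_3$. Define the traceless block diagonal matrix
\[
J(X,Y)=\diag(XX^*,\ YY^*-X^*X,\ -Y^*Y).
\]
The map $J$ is equivariant for the natural actions of $\mathrm U=\mathrm U(n_1)\times\mathrm U(n_2)\times\mathrm U(n_3)$. Let $\spec(X,Y)\in V$ list the eigenvalues of the three blocks, each in decreasing order. This map is proper. Let $\sigma$ be the image of Lebesgue measure under it. The support of $\sigma$ is the cone $\mathcal H=\spec(\mathcal M)$. Considering the matrices $X^*X$, $YY^*-X^*X$ and $-YY^*$, we see that the condition in (1) says $\mu\in\mathcal H$. Because of the inequalities on the $n_i$, each block has simple spectrum for almost all $(X,Y)$.

For $y\in V_+$, regarded as a diagonal matrix,
\begin{equation}\label{eq:trace}
\tr(Jy)=\sum|X_{ij}|^2(y'_i-y''_j)+\sum|Y_{jl}|^2(y''_j-y'''_l).
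\end{equation}
So $\int_{\mathcal M}e^{-\tr(Jy)}$ is a positive multiple of $h_\mu(y)/\varpi(y)$. Let $W_0$ be the group of permutations within the blocks. Harish-Chandra's formula \cite{HC57} states that
\[
\int_{\mathrm U}e^{-\tr(g\xi g^{-1}y)}\,dg=\frac{C_0}{\varpi(\xi)\varpi(y)}\sum_{w\in W_0}\sgn(w)\,e^{-\ip{w\xi}y},\qquad C_0\neq0 .
\]
Averaging over $\mathrm U$, we find that $h_\mu$ is the Laplace transform of the distribution
\[
S:\ \chi\mapsto C\int\frac{\sum_{w\in W_0}\sgn(w)\chi(w\xi)}{\varpi(\xi)}\,d\sigma(\xi),\qquad C\neq0 .
\]
This distribution is tempered, because $\sigma$ is homogeneous and division by $\varpi$ is continuous on alternating Schwartz functions. Each point of $W_0\mathcal H$ is the diagonal of some $J(X,Y)$. By \eqref{eq:trace}, $S$ is thus supported in the cone spanned by $P$. On $V_+$ we have $S=C\sigma/\varpi$. So \eqref{eq:laplace} gives
\begin{equation}\label{eq:density}
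C\,d\sigma(\xi)=\varpi(\xi)\,\JK_\mu(\cV_\mu(\xi))\,d\xi\qquad\text{near }\mu .
\end{equation}
Hence $\JK_\mu\circ\cV_\mu\neq0$ if and only if $\mu\in\mathcal H$. Part (1) follows from Theorem \ref{thm:location}(2).

For (2), take $n_2=b$ and $n_1\geq n_3$ in $\{b-1,b\}$. These numbers satisfy the required inequalities. Counting the factors in \eqref{eq:hHorn} gives $d=\frac12(b-1)(b-2)$. We show that $\mathcal H\cap V_+$ has interior points.

First, the open set $\spec^{-1}(V_+)$ is nonempty. Choose $YY^*$ diagonal, with $n_3$ entries equal to $2$ and the others zero. Choose $X^*X$ diagonal, with the same entries $2$, with $n_1-n_3$ entries $1$, and the others zero. The three blocks then have eigenvalues in $\{1,2\}$, $\{0,-1\}$ and $\{-2\}$. A generic small perturbation gives a point of $V_+$.

Next, $\spec$ is a submersion somewhere. Take $X^*X$ diagonal of rank $n_1$ with simple spectrum, which is possible since $n_1\geq b-1$. Take for $YY^*$ a small multiple of a matrix of rank $n_3$ with distinct nonzero eigenvalues and no zero entry. Then $YY^*-X^*X$ has simple spectrum, and $YY^*$ still has no zero entry in its eigenbasis. Replace $Y$ by $e^{t\Xi}Y$, with $\Xi$ skew-Hermitian. This fixes the first and third spectra. It moves the second at the rates given by the diagonal of $[\Xi,YY^*]$ in that eigenbasis, and these rates fill all real vectors with sum zero. The first and third spectra can be varied freely, so the rank is $N-1$.

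Where the blocks have simple spectrum, $\spec$ has the same rank as the polynomial map given by their characteristic polynomials. It is therefore a submersion on a dense open set, and $\mathcal H\cap V_+$ contains an open cone.

Shrink this cone so that it is convex and meets no proper subspace spanned by roots. For $\mu\in\mathcal L$ in the cone, $\JK_\mu\circ\cV_\mu$ is one and the same polynomial, and it is nonzero by \eqref{eq:density}. The cone contains at least $cr^{N-1}$ points of $\mathcal L$ of norm at most $r$ at which this polynomial does not vanish. By Theorem \ref{thm:location}(1), the pole at each of them has order $d+1$.
\end{proof}

\section{The residue operators}\label{sec:residueops}

Let $\mu$ be a regular vertex, and fix a branch of the resolvent at $s_0=|\mu|^2$. By \eqref{eq:RF}, the contribution of $\mu$ to its polar part is given by \eqref{eq:polar}, with $\eps_\gamma$ replaced by a linear combination $\eps$ of such forms. On the first sheet, $\eps=(-2\pi)^n\JK_\mu$. Put $v=\eps\circ\cV_\mu$, and let $\mathcal D(v)$ be the span of $v$ and all its partial derivatives.

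\begin{pro}\label{pro:range}
The orbit $W\mu$ contributes to the residue at $s_0$ the operator
\[
f\longmapsto|W|\;v(\partial_\lambda)\big(u(\lambda)\hat f(\lambda)\varphi_\lambda\big)\big|_{\lambda=\mu}\qquad(f\in C_c^\infty(V)^W).
\]
Its image is $\{g(\partial_\lambda)\varphi_\lambda|_{\lambda=\mu}:g\in\mathcal D(v)\}$, and its rank is $\dim\mathcal D(v)$. If $v(\mu)\neq0$, then $H$ has a Jordan block of size $d+1$ on this image, with eigenvalue $-s_0$ and eigenvector $\varphi_\mu$.
\end{pro}

\begin{proof}
The formula follows from \eqref{eq:Vder}, \eqref{eq:polar} and $W$-invariance. Since $\mu$ has trivial stabilizer in $W$, any finite jet at $\mu$ is the jet of some $u\hat f$. Leibniz's rule then gives the image. The map $g\mapsto g(\partial_\lambda)\varphi_\lambda|_{\lambda=\mu}$ is injective, because pairing with $f$ gives $g(\partial_\lambda)[\hat f(-\lambda)]$ at $\lambda=\mu$. Finally, $H+s_0$ multiplies $\varphi_\lambda$ by $s_0-Q(\lambda)$. Hence $(H+s_0)^{d+1}$ vanishes on the image, and
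\[
(H+s_0)^d\,v(\partial_\lambda)\varphi_\lambda\big|_{\lambda=\mu}=(-2)^d\,d!\;v(\mu)\,\varphi_\mu .\qedhere
\]
\end{proof}

In \cite{HP09,HPPb} the residues come from the finite-dimensional spherical representations. For general multiplicities their role is taken by the Jacobi polynomials of Heckman and Opdam. These are the multiples of $\varphi_{\rho+\eta}$ with $\eta\in\Lambda$ dominant \cite{HS94}.

\begin{pro}\label{pro:jacobi}
Let $m$ lie outside a certain locally finite union of affine hyperplanes. Then, for every dominant $\eta\in\Lambda$, the point $\rho+\eta$ is resonant on the first sheet. It contributes a simple pole, whose residue operator is a nonzero multiple of $f\mapsto\hat f(\rho+\eta)\,\varphi_{\rho+\eta}$.
\end{pro}

\begin{proof}
For a simple root $\alpha$ of $\Phi$ we have $\ip\alpha\rho=b_\alpha$. Apart from this identity, the quantities $\ip\alpha\rho-a_\alpha$, $\ip\alpha\rho-b_\alpha$ and $2\ip\alpha\rho$ with $\alpha\in\Phi^+$ are nonconstant affine functions of $m$. Suppose that none of these nonconstant functions takes an integral value at $m$. Then at $\mu=\rho+\eta$ we have $h_\mu=\vartheta_B$, where $B$ is the set of simple roots. The point $\mu\in V_+$ is interior to the cone spanned by $B$. So $\mu$ is a regular vertex with $d=0$ and $\JK_\mu\circ\cV_\mu=|\det B|^{-1}$. Now apply Theorem \ref{thm:location} and Proposition \ref{pro:range}.
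\end{proof}

\end{document}
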